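# The Hardy–Littlewood Lower Bound for Narrow Prime Tuples

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show, on no hypothesis, that the primes in $(N,2N]$ realise almost every pattern of diameter about $(\log N)^2$ essentially at least as often as Hardy and Littlewood predicted. The pattern has to consist of multiples of a bounded integer $W$, which may depend on $N$. For such patterns their formula holds up to a single constant factor $\kappa\ge1$; see the Theorem in Section 7. Earlier unconditional formulas for almost all patterns need the diameter to be a power of $N$.

The main step is Lemma 5, a minor arc estimate for primes in almost all intervals of length $C(\log N)^2$. It is proved in Sections 3–5, by reading a bilinear form as a sum over nearly parallel vectors and sieving on $\mathrm{SL}_2(\mathbb Z)$.

*2020 Mathematics Subject Classification:* Primary 11N05; Secondary 11N36, 11P32.

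---

**1.** Throughout, $N$ is a large integer, $L=\log N$, and $k\ge2$ is fixed. Let $\varpi(n)=L$ if $n$ is a prime in $(N,2N]$, and $\varpi(n)=0$ otherwise. For $\mathcal H=(h_1,\dots,h_k)\in\mathbb Z^k$ we put

$$T(\mathcal H)=\frac1N\sum_n\varpi(n+h_1)\cdots\varpi(n+h_k).\tag{1.1}$$

Let $\Omega(p)$ be the set of the classes $-h_j \bmod p$. When the $h_j$ are distinct, we put

$$\mathfrak S(\mathcal H)=\prod_p\sigma_p,\qquad \sigma_p=\Big(1-\frac{|\Omega(p)|}p\Big)\Big(1-\frac1p\Big)^{-k}.\tag{1.2}$$

The conjecture of Hardy and Littlewood is that

$$T(\mathcal H)=\mathfrak S(\mathcal H)+o(1).\tag{1.3}$$

The sieve of Goldston, Pintz and Yıldırım [2], its smoothing by Motohashi and Pintz [11], and the work of Zhang [16] and Maynard [10] are directed at a qualitative form of (1.3); see [14] for a recent step. They have shown that a positive proportion of admissible tuples have $T(\mathcal H)>0$ for infinitely many $N$. The lower bounds found in this way lose a power of $L$ against (1.3).

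The formula itself is known for almost all tuples in a long range. For pairs $(0,h)$ with $h\le H$ one may take $H\ge N^{8/33+\varepsilon}$, by Matomäki, Radziwiłł and Tao [9]. For progressions $(0,h,\dots,(k-1)h)$ one may take $H\ge N^{1/3+\varepsilon}$, by [8]. In the parallel problem of Goldbach, Kaczorowski, Perelli and Pintz [7] reached a power of $L$ under the generalised Riemann hypothesis. Without a hypothesis, Tao and Ziegler [15] and Shao [13] found progressions of primes whose diameter is a power of $L$.

There is a known obstacle to going further. If (1.3) holds for almost all pairs in $[1,H]^2$, then the prime number theorem holds in almost all intervals of length $H$. This is known for $H\ge N^{2/15+\varepsilon}$ [5], while Selberg's theorem [12] gives it for $H/L^2\to\infty$ under the Riemann hypothesis.

Our aim is to reach Selberg's range unconditionally. We shall find a bounded $W$, an $H\ll L^2$ and a number $\kappa\ge1$ such that

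$$|T(\mathcal H)-\kappa\,\mathfrak S(\mathcal H)|\le\varepsilon\,\mathfrak S(\mathcal H)\tag{1.4}$$

for all but a proportion $\varepsilon$ of the tuples of multiples of $W$ in $[1,H]^k$. This falls short of (1.3): we do not show that $\kappa=1$ or $W=1$, and nothing is proved about an individual tuple.

Hölder's inequality shows at once that the mean of $T$ is at least $1-o(1)$. That does not control a typical tuple, for the primes in each short interval might favour a Bohr set, and $T$ would then oscillate with an irrational frequency. Most of our work goes into excluding this. The use of Cauchy's inequality under a sieve majorant follows Green and Tao [4]. The choice of $W$ and $H$ is the energy argument of the regularity method, as in Green [3]. Section 2 is in the spirit of Gallagher [1].

Besides the prime number theorem and the large sieve inequality, we need two classical facts. The first is the fundamental lemma of the sieve [6, Lemma 6.3].

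**Lemma 1.** *Let $\mathcal A$ be a finite set with subsets $\mathcal A_p$, $p\le z$. Suppose that $|\bigcap_{p|q}\mathcal A_p|=g(q)X+r_q$ for the square-free $q$ composed of these primes, where $g$ is multiplicative and $0\le g(p)\le\min(c/p,1-1/c)$. Then, for $s\ge1$, the number of elements lying in no $\mathcal A_p$ is*

$$X\prod_{p\le z}(1-g(p))\,\big(1+O_c(e^{-s})\big)+O\Big(\sum_{q\le z^s}|r_q|\Big).\tag{1.5}$$

In our applications it can happen that $g(p)=1$ for some $p$. The count and the main term then both vanish.

For the second fact, put $e(x)=e^{2\pi ix}$ and $U_J(\beta)=J^{-1}\sum_{j=1}^Je(j\beta)$.

**Lemma 2.** *If $M,J\ge Q\ge1$, and $\|q\beta\|>Q/(MJ)$ for $1\le q\le Q$, then*

$$\frac1M\sum_{|n|\le M}|U_J(n\beta)|^2\ll\frac1Q.\tag{1.6}$$

This is Vinogradov's estimate. Dirichlet's theorem supplies a reduced fraction with $|\beta-a/q|\le q^{-2}$ and $Q<q\le MJ/Q$. On a run of at most $\lceil q/2\rceil$ consecutive $n$ the points $n\beta$ are $1/(2q)$-spaced. The large sieve therefore bounds the left side by $O((q^{-1}+M^{-1})(1+q/J))$.

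*Convention.* The integer $H$ satisfies $L^2\le H\le N^{1/10}$. The constant $c$ and the implied constants may depend on $k$ and on fixed exponents $r$; any other dependence is shown by a subscript. The parameters $\delta,\eta,\delta_1,w,Q,W$ stay bounded as $N\to\infty$, and $N$ is large in terms of them. The symbol $\mathbb E$ denotes a mean value.

**2.** We begin with the tails of singular series. Let $\Delta\neq0$ be a random integer and let $\sigma_p\ge0$ be random numbers, with

$$\mathrm{Prob}(p\mid\Delta)\ll p^{-1},\qquad \mathrm{Prob}(\sigma_p=0)\ll p^{-2}.\tag{2.1}$$

Suppose that $\sigma_p=1+O(p^{-2})$ if $p\nmid\Delta$, and that $\sigma_p$ is $0$ or $1+O(p^{-1})$ if $p\mid\Delta$. We write $\mathfrak S_y=\prod_{p\le y}\sigma_p$.

Any fixed power of $\mathfrak S_y$ is $O(\Pi)$, where $\Pi=\prod_{p|\Delta}(1+c/p)$. Expanding $\Pi$ and sorting the terms by their largest prime, we have, for every fixed $c$,

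$$\mathbb E\,\Pi\ll1+\sum_pp^{-2}\prod_{p'<p}(1+c/p')\ll1.$$

Also, the mean of $\sum_{p>w,\,p|\Delta}1/p$ is $O(1/w)$. Hence $\prod_{w<p\le y}\sigma_p=1+O(w^{-1/2})$ outside an event of probability $O(w^{-1/2})$. Cauchy's inequality now gives:

**Lemma 3.** *Under these assumptions we have, for $w\le y\le\infty$,*

$$\mathbb E\,\Pi^r\ll1,\qquad\mathbb E\,\mathfrak S_y^r\ll1,\qquad \mathbb E\,|\mathfrak S_y-\mathfrak S_w|^2\ll w^{-1/4}.\tag{2.2}$$

This applies to (1.2), with $\Delta=\prod_{i<j}(h_i-h_j)$, when the $h_j$ are distinct and range over intervals of a common length $Z$ inside $[-cZ,cZ]$.

Next let $z=N^\delta$ with $0<\delta\le\frac1{10}$. Let $\rho$ be the indicator of the integers with no prime factor $\le z$, and put $V(z)=\prod_{p\le z}(1-1/p)\asymp1/(\delta L)$. Lemma 1 gives, for distinct $h_j$ with $|h_j|\le N^{1/2}$,

$$\sum_{N<n\le2N}\prod_{j=1}^r\rho(n+h_j)=NV(z)^r\,\mathfrak S_z(\mathcal H)\big(1+O(e^{-1/(2\delta)})\big)+O(N^{2/3}).\tag{2.3}$$

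Since $\varpi\le L\rho$, the case $\delta=\frac1{10}$ shows that $T(W\mathcal H)\ll(W/\varphi(W))^{r-1}\Pi$ for $r$ distinct entries. Each repetition of an entry multiplies $T$ by $L$. Thus, by Lemma 3,

$$\frac1N\sum_n\Big(\frac1Z\sum_{j=1}^Z\varpi(n+Wj)\Big)^r\ll\Big(\frac W{\varphi(W)}\Big)^{r-1}\qquad(L\le Z\le N^{1/2}/W),\tag{2.4}$$

and, as $H\ge L^2$,

$$H^{-r}\sum_{\mathcal H\in[1,H]^r}T(\mathcal H)^2\ll1.\tag{2.5}$$

Let $\nu$ be the restriction of $L\rho$ to $(N,2N]$. With $\nu$ in place of $\varpi$ and $W=1$, the left side of (2.4) is $O(\delta^{-r})$.

**3.** In this section we count nearly parallel vectors with sifted coordinates. Let

$$0<\eta\le\tfrac12\delta,\qquad0<\delta_1\le\tfrac1{10}\eta,\qquad H\le N^{\delta_1/10},\qquad \tfrac12z\le A\le N^{1/2-\eta}.\tag{3.1}$$

Put $z_1=N^{\delta_1}$, $V=V(z_1)$, $s=\eta/(10\delta_1)$ and $B=N/(2A)$. Let $\mathcal V$ be the set of primitive vectors $(a,b)\in(A,2A]\times(B,4B]$ such that $ab$ has no prime factor $\le z_1$. We write $[v,v']$ for the determinant of two vectors. For $1\le r\le4$, let $\mathcal N_r$ be the number of tuples of distinct $v_1,\dots,v_r\in\mathcal V$ with $|[v_1,v_j]|\le8H$ for all $j$.

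Given $v_1=(a,b)$, there is a unique integral $v^*=(a^*,b^*)$ with $[v_1,v^*]=1$ and $0\le a^*<a$. Write

$$v_j=h_jv^*+m_jv_1,\qquad\xi=a^*/a,\qquad t_j=h_j\xi+m_j,$$

so that $(h_1,m_1)=(0,1)$. Then

$$v_j=(t_ja,\ t_jb+h_j/a),\qquad D_{ij}:=[v_i,v_j]=m_ih_j-m_jh_i=t_ih_j-t_jh_i.\tag{3.2}$$

We call $\mathbf u=(h_j,m_j)_{2\le j\le r}$ the type of the tuple, and put $\Delta=\prod_{i<j}D_{ij}$. We have $|h_j|\le8H$ and $\frac12<t_j<2$, so there are $O(H^6)$ types. Each has $\Delta\ne0$.

Fix a type. We have to count the matrices $(v_1,v^*)$ of determinant one, with $0\le a^*<a$, for which every $v_j$ lies in the box and has sifted coordinates. Primitivity is then automatic, because a common factor of the coordinates of $v_j$, $j\ge2$, divides $h_j$, and $0<|h_j|<z_1$.

For $\lambda=2,4$, let $\phi_\lambda$ be the length of $\bigcap_j(1/t_j,\lambda/t_j]$. Put $\Phi=\phi_2\phi_4$ if all $t_j$ are positive, and $\Phi=0$ otherwise. Then $\Phi$ is a Lipschitz function of $(t_2,\dots,t_r)$, vanishing outside $(\frac12,2)^{r-1}$.

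For coprime $a,a^*$, the vectors $(b,b^*)$ with $ab^*-a^*b=1$ form a progression with difference $(a,a^*)$. Modulo $q$ it runs through all $q$ solutions of the corresponding congruence. The conditions on the second coordinates in (3.2) leave $B\phi_4/(aq)+O(1)$ terms in each class.

We next sum over the coprime $(a,a^*)$ in a given primitive class modulo $q$. They range over the convex polygon $0\le a^*<a$, $A<t_ja\le2A$. There the weight $B\phi_4/a$ is $O(B/A)$, and has Lipschitz constant $O(BH/A^2)$. Möbius inversion replaces the sum by an integral, with an error $O(BHL)$. Since $da^*=a\,d\xi$, we find that each element of $\mathrm{SL}_2(\mathbb Z/q\mathbb Z)$ is represented

$$\frac{3N}{\pi^2\,|\mathrm{SL}_2(\mathbb Z/q\mathbb Z)|}\int_0^1\Phi\,d\xi+O(A^2+BHL)\tag{3.3}$$

times. By (3.1), the error is $O(N^{1-\eta})$.

The two coordinates of $v_j$ are linear forms in $(h_j,m_j)$. For a random element of $\mathrm{SL}_2(\mathbb F_p)$, their kernels are a random ordered pair of distinct points of $\mathbb P^1(\mathbb F_p)$. Suppose that no $(h_j,m_j)$ vanishes modulo $p$, and that these vectors define $n_p$ points of the line. The proportion of matrices for which $p$ divides no coordinate is then

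$$1-g(p)=\frac{(p+1-n_p)(p-n_p)}{(p+1)p}.\tag{3.4}$$

If some $(h_j,m_j)$ does vanish, then $g(p)=1$. We put $\sigma_p=(1-g(p))(1-1/p)^{-2r}$, and define $\mathfrak S_y(\mathbf u)$ accordingly. As $n_p=r$ for $p\nmid\Delta$, these factors have the shape required in Section 2.

It remains to check (2.1). Give the pairs $(\xi,\mathbf u)$ with $0\le\xi<1$, $|h_j|\le8H$ and $\frac12<t_j<2$ the product of Lebesgue and counting measure. For each $\xi$ and $h_j$ there are one or two values of $m_j$. So the total mass is $\asymp H^{r-1}$, and we normalise it to one.

The factors $D_{1j}=h_j$ of $\Delta$ plainly satisfy (2.1). If $p\mid h_j\ne0$, then $p\mid m_j$ only on a set of $\xi$ of measure $O(1/p)$. This gives the second bound in (2.1).

Now let $i,j\ge2$, and fix non-zero $h_i,h_j$, with greatest common divisor $d$ and $h=\max(|h_i|,|h_j|)$. Then $D_{ij}$ is a multiple of $d$ and is $O(h)$. Each of its values arises from $O(d)$ pairs $(m_i,m_j)$, and each pair confines $\xi$ to an interval of length $O(1/h)$. Hence $p\mid D_{ij}\ne0$ has probability $O((p,d)/p)$, and $D_{ij}=0$ has probability $O(d/h)$. Averaging over $h_i,h_j$, we get

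$$\mathrm{Prob}(p\mid\Delta\neq0)\ll p^{-1},\qquad\mathrm{Prob}(\Delta=0)\ll H^{-1}\log H.\tag{3.5}$$

Thus Lemma 3 applies on $\Delta\ne0$. From (3.3) and Lemma 1, with $z_1^s=N^{\eta/10}$, we obtain:

**Lemma 4.** *Under (3.1), the number of tuples of a given type $\mathbf u$ with $\Delta\ne0$ is*

$$\frac3{\pi^2}NV^{2r}\,\mathfrak S_{z_1}(\mathbf u)\big(1+O(e^{-s})\big)\int_0^1\Phi\,d\xi+O(N^{1-3\eta/5}).\tag{3.6}$$

*In particular, $\mathcal N_r\ll NH^{r-1}V^{2r}$.*

**4.** We now estimate a bilinear form, retaining (3.1). Let $\theta$ be a real number with

$$\|q\theta\|>Q/H\qquad(1\le q\le Q),\tag{4.1}$$

and put $\Psi(h)=\max(0,1-|h|/H)\,e(h\theta)$. Let $\alpha_a$ and $\beta_b$ be real, bounded in absolute value by $\rho$, and supported on $(A,2A]$ and $(B,4B]$ respectively. Consider

$$\mathcal B=\sum_{a,b,a',b'}\alpha_a\beta_b\alpha_{a'}\beta_{b'}\Psi(ab-a'b').\tag{4.2}$$

The terms with $ab=a'b'$ contribute $O_\delta(N/L^2)$, since $ab$ has $O_\delta(1)$ divisors. In the other terms we exchange partners, putting

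$$v=(a,b'),\qquad v'=(a',b).$$

Then $ab-a'b'=[v,v']$. Both vectors are primitive, since $0<|[v,v']|<z$. So the rest of (4.2) is

$$\mathcal B'=\sum_{v\ne v'\in\mathcal V}F(v)F(v')\Psi([v,v']),\qquad|F|\le1.$$

If two vectors of $\mathcal V$ both have determinant at most $H$ in absolute value with a third, then their slopes differ by at most $2H/A^2$. Their own determinant is then at most $8H$ in absolute value. We apply Cauchy's inequality in $v$, and then in the two resulting copies of $v'$, keeping all variables in $\mathcal V$. This gives

$$|\mathcal B'|^2\le\mathcal N_1\Big(\mathcal N_2+\mathcal N_2^{1/2}(\mathcal N_3+|\mathcal C|)^{1/2}\Big),\tag{4.3}$$

where

$$\mathcal C=\sum\Psi(D_{13})\overline{\Psi(D_{14})}\,\overline{\Psi(D_{23})}\Psi(D_{24}),$$

the sum being over distinct $v_1,\dots,v_4\in\mathcal V$.

The summand depends only on the type. We insert (3.6), replace $\mathfrak S_{z_1}$ by $\mathfrak S_w$ using Lemma 3, and restore the types with $\Delta=0$ using (3.5). Thus

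$$\mathcal C\ll NV^8\Big(\int_0^1|\mathcal S(\xi)|\,d\xi+H^3(e^{-s}+w^{-1/8})\Big),\tag{4.4}$$

with

$$\mathcal S(\xi)=\sum_{\mathbf u}\mathfrak S_w(\mathbf u)\,\Phi\,\Psi(D_{13})\overline{\Psi(D_{14})}\,\overline{\Psi(D_{23})}\Psi(D_{24}).$$

Here $\mathbf u$ may run over all of $\mathbb Z^6$, since by (3.2) the summand vanishes unless all $|h_j|\le6H$.

Fix $\xi$. The points $u_j=(h_j/H,t_j)$ belong to a lattice of covolume $1/H$, which has $O(H)$ points in any fixed bounded region. Let $u_0$ be a shortest non-zero vector of this lattice, and let $\lambda\ll H^{-1/2}$ be its length.

If $\lambda<H^{-3/4}$, then $\|h\xi\|<H^{-3/4}$ for some $1\le h<H^{1/4}$. Such $\xi$ have measure $O(H^{-1/2})$, and for them the trivial bound $\mathcal S(\xi)\ll_wH^3$ suffices. We may therefore suppose that $\lambda\ge H^{-3/4}$.

The summand of $\mathcal S(\xi)$ is a product of three factors. The first is $\mathfrak S_w$, which has period $P=\prod_{p\le w}p$. The second is a Lipschitz function of $(u_2,u_3,u_4)$ with bounded support. The third is

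$$e\big(-\theta H\,[u_1-u_2,\,u_3-u_4]\big).$$

Let $\tau=Q^{-1/3}$ and $J=\lfloor\tau/(P\lambda)\rfloor$. We replace $u_3$ by $u_3+jPu_0$ and average over $1\le j\le J$. The first factor is unchanged, and the second changes by $O(\tau)$. Hence

$$\mathcal S(\xi)\ll_w\tau H^3+H^2\sum_{u_2}|U_J(P\theta n)|,\qquad n=H[u_1-u_2,u_0],\tag{4.5}$$

where $u_2$ lies in a bounded region.

The number $n$ is an integer with $|n|\le M=cH\lambda$, and each of its values comes from $O(1/\lambda)$ points $u_2$. Taking $c\ge2$, we have $MJ\ge\tau H/P$. Both $M$ and $J$ tend to infinity with $N$. By (4.1), Lemma 2 applies to $\beta=P\theta$ with $\tau Q/P$ in place of $Q$; its conclusion is trivial if $\tau Q/P<1$. It follows that

$$\mathcal S(\xi)\ll_wH^3\big(\tau+(\tau Q)^{-1/2}\big)\ll H^3Q^{-1/3}.$$

Returning to (4.3) and (4.4), and using Lemma 4, we arrive at

$$\frac{L^4}{NH}\,\mathcal B\ll\delta_1^{-4}\Big(e^{-\eta/(10\delta_1)}+w^{-1/8}+O_w(Q^{-1/3})+\frac{L^2}H\Big)^{1/4}+O_\delta\Big(\frac{L^2}H\Big).\tag{4.6}$$

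**5.** We pass from bilinear forms to primes. With $S(\alpha)=\sum_n\varpi(n)e(n\alpha)$, let

$$I(\theta)=\frac1N\int_0^1|S(\alpha)U_H(\theta-\alpha)|^2d\alpha=\frac1N\sum_y\Big|\frac1H\sum_{y<n\le y+H}\varpi(n)e(n\theta)\Big|^2.\tag{5.1}$$

By (2.4), $I(\theta)\ll1$ for every $\theta$.

Now assume (4.1). Let $\|f\|_\theta^2$ be the last expression in (5.1), with $f$ in place of $\varpi$ and with $y$ restricted to $[N,2N-H]$. Then $\|\cdot\|_\theta$ is a seminorm, and $I(\theta)=\|\varpi\|_\theta^2+o(1)$. For real $f$ of finite support,

$$\|f\|_\theta^2\le\frac1{NH}\sum_{n,n'}f(n)f(n')\Psi(n-n').\tag{5.2}$$

Since $\rho$ is completely multiplicative, Chebyshev's identity gives

$$\rho(n)\log n=\sum_{ab=n}\Lambda(a)\rho(a)\rho(b).$$

Separating the term $b=1$, we get on $(N,2N]$

$$\varpi=\nu-f_1-f_2+f_3.\tag{5.3}$$

Here $f_1$ collects the terms with $z<\min(a,b)\le N^{1/2-\eta}$, and $f_2$ those with $\min(a,b)>N^{1/2-\eta}$. The remainder $f_3$ is $O(\rho)$, except at proper prime powers, where it is $O(L)$. Thus $\|f_3\|_\theta=o(1)$.

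For $\nu$ we use (5.2), (2.3) and Lemma 3. The diagonal $n=n'$ contributes $o(1)$. The function $\mathfrak S_w(0,h)$ has period $P$, and for $Q\ge P$ we have, by (4.1),

$$\frac1H\sum_h\Psi(h)e(bh/P)=|U_H(\theta+b/P)|^2\le(P/Q)^2.$$

Therefore

$$\|\nu\|_\theta^2\ll\delta^{-2}\big(e^{-1/(2\delta)}+w^{-1/8}+O_w(Q^{-2})\big).\tag{5.4}$$

Next, $0\le f_2\le2\nu$, and

$$\sum_nf_2(n)\ll\frac N{\delta L}\sum_{N^{1/2-\eta}<a<2N^{1/2+\eta}}\frac{\Lambda(a)}a\ll\frac{\eta N}\delta.$$

So the averages of $f_2$ over $(y,y+H]$ have first moment $O(\eta/\delta)$ and third moment $O(\delta^{-3})$. By Cauchy's inequality,

$$\|f_2\|_\theta^2\ll\eta^{1/2}\delta^{-2}.\tag{5.5}$$

In $f_1$ we split the smaller variable into $O(L)$ ranges $(A,2A]$. On $(N,2N]$ each piece is $L$ times a convolution $\alpha*\beta$ of the kind treated in Section 4. By (5.2) and the triangle inequality, $\|f_1\|_\theta^2$ is bounded by a constant multiple of the right side of (4.6).

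We now choose $\delta$, $\eta$ and $\delta_1$ small, in this order, then $w$ large, and finally $Q$ large. From (4.6) and (5.3)–(5.5) we obtain:

**Lemma 5.** *Let $\varepsilon>0$, let $Q$ be large in terms of $\varepsilon$, and let*

$$QL^2\le H\le N^{1/Q}.\tag{5.6}$$

*Then, for large $N$, we have $I(\theta)\le\varepsilon$ for every $\theta$ satisfying (4.1).*

**6.** We shall deduce that $T$ is almost periodic. Let $Q$ be an integer for which Lemma 5 holds with a small $\varepsilon_0$ in place of $\varepsilon$. Assume (5.6), and let

$$d\equiv0\pmod{Q!},\qquad|d|\le H/Q^2.\tag{6.1}$$

Put $R(h)=T(0,h)$ and $f(n)=\varpi(n+d)-\varpi(n)$. Then

$$R_f(h):=\frac1N\sum_nf(n)f(n+h)=2R(h)-R(h+d)-R(h-d).$$

Let $\gamma(h)$ be the same expression with the value $R(0)\ll L$ replaced by zero. It is an even function of $h$. By Section 2, we have $\gamma(h)\ll(\log L)^c$, and each moment of $\gamma(h-h')$ over $h,h'\in[1,H]$ is $O(1)$. Let $\Gamma$ be the matrix $(\gamma(h-h')/H)_{1\le h,h'\le H}$. Its Hilbert–Schmidt norm is $O(1)$.

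We first show that its operator norm is small. The quadratic form of the matrix $(R_f(h-h'))$ is

$$\frac1N\int_0^1\Big|\sum_{h\le H}x_he(h\alpha)\Big|^2|1-e(d\alpha)|^2|S(\alpha)|^2d\alpha.$$

Divide the circle into $H$ equal arcs. By the large sieve, the maxima of the first factor on these arcs add up to $O(H\sum|x_h|^2)$. The arc with centre $\theta$ has mass $O(I(\theta))$ with respect to $N^{-1}|S|^2d\alpha$. If $\theta$ satisfies (4.1), this mass is $O(\varepsilon_0)$. If it does not, the mass is $O(1)$, and (6.1) gives $\|d\alpha\|\ll1/Q$ on the arc. Removing the terms $R(0)$ changes the norm by $O(L/H)$. Hence

$$\|\Gamma\|\ll\varepsilon_0+Q^{-2}.\tag{6.2}$$

Next, with all shifts averaged over $[1,H]$, we have

$$\mathbb E\,R_f(h-h')^2=\mathbb E\,\gamma(h-h')R_f(h-h')+O(Q^{-1/2}),$$

since the mean square of $R_f-\gamma$ is $O(L^2/H)$. The mean on the right is a combination of the three sums

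$$\mathcal R_t=\frac1N\sum_n\mathbb E\,\gamma(h-h')\varpi(n+h)\varpi(n+h'+t),\qquad t=0,\pm d.$$

We use $\varpi\le\nu$, with a new value of $\delta$, and apply Cauchy's inequality twice. Writing $\gamma_{ij}=\gamma(h_i-h_j)$, we get

$$\mathcal R_t^4\ll\delta^{-4}\,\mathbb E\,\gamma_{13}\gamma_{14}\gamma_{23}\gamma_{24}\,\frac1N\sum_n\nu(n+h_1)\nu(n+h_2)\nu(n+h_3+t)\nu(n+h_4+t).$$

Coincidences among the four shifts contribute $O_\delta((\log L)^cL/H)=o(1)$. For the other terms we insert (2.3), and replace $\mathfrak S_z$ by $\mathfrak S_w$.

On fixing the classes of the $h_j$ modulo $P$, we are left with $P^4$ traces. Each is the trace of a product of four copies of $\Gamma$, separated by coordinate projections. Bounding two copies in operator norm and two in Hilbert–Schmidt norm, we see that each trace is $O(\|\Gamma\|^2)$. Thus

$$\mathcal R_t^4\ll\delta^{-8}\big(e^{-1/(2\delta)}+w^{-1/8}+O_w(\|\Gamma\|^2)\big).\tag{6.3}$$

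Choosing $\delta$, $w$, $\varepsilon_0$ and $Q$ in turn, we can make $\mathbb E\,R_f(h-h')^2$ as small as we please.

Finally, let $\mathcal H$ range over $\mathcal I_1\times\dots\times\mathcal I_k$, each $\mathcal I_j$ being a set of $H$ consecutive integers. Put

$$K_1(n,n')=\mathbb E_{h\in\mathcal I_1}f(n+h)f(n'+h),$$

and define $K_j$ for $j\ge2$ in the same way, with $\mathcal I_j$ and $\varpi$. Then

$$\mathbb E\,|T(h_1+d,h_2,\dots,h_k)-T(\mathcal H)|^2=\frac1{N^2}\sum_{n,n'}K_1K_2\cdots K_k.\tag{6.4}$$

We have $N^{-2}\sum K_1^2=\mathbb E\,R_f(h-h')^2$. For $j\ge2$, the sum $N^{-2}\sum K_j^{2k-2}$ is the left side of (2.5) with $r=2k-2$. By Hölder's inequality, (6.4) is small. Shifting the entries one at a time, we obtain:

**Lemma 6.** *Let $\varepsilon>0$, let the integer $Q$ be large in terms of $k$ and $\varepsilon$, and assume (5.6). If each entry of $\mathbf d\in\mathbb Z^k$ satisfies (6.1), then, for large $N$,*

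$$\mathbb E\,|T(\mathcal H+\mathbf d)-T(\mathcal H)|\le\varepsilon,\tag{6.5}$$

*the mean being taken over any cube of side $H$.*

**7.** We can now give (1.4) its precise form.

**Theorem.** *Let $k\ge2$ and $\varepsilon>0$. There is a constant $C=C(k,\varepsilon)$ such that for every $N\ge C$ there is a positive integer $W\le C$ with the following property. For all but at most $C$ of the powers of two $H$ in the range*

$$(\log N)^2\le H\le N^{1/C},$$

*there is a number $\kappa$ with $1\le\kappa\ll_k1$ such that*

$$|T(\mathcal H)-\kappa\,\mathfrak S(\mathcal H)|\le\varepsilon\,\mathfrak S(\mathcal H)\tag{7.1}$$

*for all but a proportion $\varepsilon$ of the tuples $\mathcal H\in[1,H]^k$ whose entries are multiples of $W$. In particular, each tuple satisfying (7.1) has at least*

$$(1-\varepsilon)\,\mathfrak S(\mathcal H)\frac N{(\log N)^k}$$

*translates consisting of primes in $(N,2N]$.*

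*Remark.* Since at most $C$ scales are lost, for large $N$ one may take $H\le2^{C+1}(\log N)^2$.

For the proof, let $\varepsilon_1>0$ be small and $\ell=\lceil\varepsilon_1^{-2}\rceil$. We define a chain $W_0\mid W_1\mid\dots\mid W_\ell$, starting with $W_0=k!$. Given $W_i$, take an integer $Q_i\ge W_i$ so large that two conditions hold. First, Lemma 6 is valid with $Q_i$ and $\varepsilon_1W_i^{-k}$ in place of $Q$ and $\varepsilon$. Second, by Lemma 3,

$$\mathbb E\,|\mathfrak S-\mathfrak S_{Q_i}|\le\varepsilon_1W_i^{-k}\tag{7.2}$$

over the tuples in $[1,H]^k$ with distinct entries. Then put $W_{i+1}=Q_i!$. The chain depends only on $k$ and $\varepsilon_1$.

Let $Y\le N^{1/3}$ be of the form $2^jW_\ell$ with $2^j\ge L^2$, and let $Y_0$ be the least such number. Divide the integers into blocks $(mY,(m+1)Y]$. Let $F_{i,Y}(n)$ be the mean of $\varpi$ over those integers of the block of $n$ that are congruent to $n$ modulo $W_i$. Put

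$$G_{i,Y}=\frac{\varphi(W_i)}{W_i}F_{i,Y},\qquad\chi_i(n)=\frac{W_i}{\varphi(W_i)}\mathbf 1_{(n,W_i)=1},$$

and

$$\|g\|^2=\frac1N\sum_n|g(n)|^2,\qquad\|g\|_*^2=\frac1N\sum_n\chi_\ell(n)|g(n)|^2.$$

The function $F_{i,Y}$ is at most twice an average of translates of $\varpi$ by consecutive multiples of $W_i$. So (2.4) gives

$$\frac1N\sum_n\chi_i(n)G_{i,Y}(n)^r\ll1,\tag{7.3}$$

with a constant independent of the chain.

We first choose the modulus. With respect to $\|\cdot\|_*$, the function $G_{i,Y}$ is the orthogonal projection of $G_{\ell,Y}$ onto the functions of the block and of the class modulo $W_i$. These spaces increase with $i$. By (7.3), there is therefore an $i<\ell$ with

$$\|G_{i+1,Y}-G_{i,Y}\|_*\ll\varepsilon_1\tag{7.4}$$

for $Y=Y_0$. The same holds for every larger $Y$, since enlarging the blocks is again an orthogonal projection. We fix this $i$, and write

$$W=W_i,\qquad W'=W_{i+1},\qquad Q=Q_i,\qquad\varepsilon_2=\varepsilon_1W^{-k}.$$

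Next we choose the scales. Let $K$ be a power of two, large in terms of $W_\ell$ and $\varepsilon_1$. For a power of two $H$, put

$$Y_1=W_\ell H/K^2,\qquad Y_2=W_\ell KH,\qquad F_1=F_{i+1,Y_1},\qquad F_2=F_{i+1,Y_2}.$$

Call $H$ good if $H\ge K^3L^2$ and $\|F_1-F_2\|\le\varepsilon_2$. The differences $F_{i+1,Y}-F_{i+1,2Y}$ are mutually orthogonal, so

$$\sum_{H\ge K^3L^2}\|F_1-F_2\|^2\ll\|F_{i+1,Y_0}\|^2\log K\ll W_\ell\log K.$$

Thus the number of $H$ that are not good is bounded in terms of $k$ and $\varepsilon_1$. From now on $H$ is good, and $H\le N^{1/Q}$.

Let $Z=H/K$, and let $\mathcal Mg(n)=Z^{-1}\sum_{j=1}^Zg(n+W'j)$. The sum of $\varpi-F_1$ over a class modulo $W'$ in a complete block is zero. Only the two end blocks therefore contribute to $\mathcal M(\varpi-F_1)$, and

$$|\mathcal M\varpi(n)-\mathcal MF_1(n)|\le\frac{W_\ell}K\big(F_1(n+W')+F_1(n+W'Z)\big).$$

The function $F_2$ has period $W'$ within each of its blocks. So $\mathcal MF_2$ differs from it only within distance $H$ of the end of a block, and $\|\mathcal MF_2-F_2\|\ll K^{-1/2}\|F_2\|$. As $H$ is good and $K$ is large, we conclude that

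$$\|\mathcal M\varpi-F_2\|\ll\varepsilon_2.\tag{7.5}$$

We now modify (1.1) three times. Each step costs $O(\varepsilon_2)$ in mean over $\mathcal H\in[1,H]^k$.

First we replace $\varpi$ by $\mathcal M\varpi$. The result is an average of the values $T(\mathcal H+\mathbf d)$, and Lemma 6 applies because $W'Z\le H/Q^2$.

Second we replace $\mathcal M\varpi$ by $F_2$, one factor at a time. Here we use (7.5) and Hölder's inequality. The averages of both functions over $H$ consecutive integers have moments $O(1)$, by (2.4) with modulus one.

Third we replace $F_2(n+h)$ by $F_2(n;h)$, the value of $F_2$ on the class of $n+h$ in the block of $n$. This affects only the last $H$ integers of each block, and costs $O(W_\ell^k/K)$.

Restricting to the multiples of $W$ loses a factor $O(W^k)$. Hence, with the mean now taken over the tuples of the Theorem,

$$\mathbb E\,|T(\mathcal H)-T^*(\mathcal H)|\ll\varepsilon_1,\qquad T^*(\mathcal H)=\frac1N\sum_n\prod_{j=1}^kF_2(n;h_j).\tag{7.6}$$

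It remains to evaluate $T^*$. Put $G=G_{i,Y_2}$, $G'=G_{i+1,Y_2}$ and $\omega=W/\varphi(W)$. Let $\chi$ be the product of $(1-1/p)^{-1}\mathbf 1_{p\nmid n}$ over the primes that divide $W'$ but not $W$. When all $h_j$ are multiples of $W$,

$$T^*(\mathcal H)=\frac{\omega^{k-1}}N\sum_n\chi_i(n)\prod_{j=1}^k\chi(n+h_j)G'(n;h_j).$$

Up to an error $o(1)$, the $h_j$ are independent and uniformly distributed over the multiples of $W$ modulo $W'$. For such an $h$, the mean of $\chi(n+h)$ is $1$, and the mean of $\chi(n+h)G'(n;h)$ is $G(n)$. We replace each $G'(n;h_j)$ by $G(n)$ in turn. By (7.3) and (7.4), the mean of the absolute error is at most

$$\frac{k\omega^{k-1}}N\sum_n\chi_{i+1}(n)G(n)^{k-1}|G'(n)-G(n)|\ll\varepsilon_1\omega^{k-1}.\tag{7.7}$$

By the Chinese remainder theorem, applied in each block, what remains is exactly

$$\kappa\,\mathfrak S_Q(\mathcal H),\qquad\kappa=\frac1N\sum_n\chi_i(n)G(n)^k.\tag{7.8}$$

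We have $\kappa\ll1$ by (7.3). On the other hand, $N^{-1}\sum\chi_iG=N^{-1}\sum\varpi=1+o(1)$ by the prime number theorem. Also $G$ is supported on the blocks that meet $(N,2N]$, where $\chi_i$ has total mass $(1+o(1))N$. Hölder's inequality gives $\kappa\ge1-o(1)$, so we may replace $\kappa$ by $\max(\kappa,1)$.

The tuples with a repeated entry form a proportion $o(1)$. Over the others, (7.2) and (7.6)–(7.8) give

$$\mathbb E\,|T(\mathcal H)-\kappa\,\mathfrak S(\mathcal H)|\ll\varepsilon_1\omega^{k-1}.$$

Since $k!\mid W$, each of these tuples has $\mathfrak S(\mathcal H)\gg\omega^{k-1}$. Therefore (7.1) fails for a proportion $O(\varepsilon_1/\varepsilon)$. Taking $\varepsilon_1$ to be a small multiple of $\varepsilon^2$ completes the proof.

*Concluding Remark.* The exponent $2$ arises in (4.3). A vector of $\mathcal V$ has about $H/L^2$ neighbours, and Cauchy's inequality gains only when this number is large.

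By (7.8), $\kappa$ is the $k$th moment of the local density of the primes. To show that $\kappa=1+o(1)$ would be to prove the prime number theorem in almost all blocks, in the classes modulo $W$. Our method does not do this.

The proof of Lemma 6 is unchanged if a factor $\varpi(n+h_j)$ in (1.1) is replaced by $\varpi(h_j-n)$. So the number of representations of an integer as a sum of two primes from $(N,2N]$ is also almost periodic, in every interval whose length satisfies (5.6). No lower bound follows there, because (7.8) is replaced by a correlation of densities at different places.

**References**

[1] P. X. Gallagher. On the distribution of primes in short intervals. Mathematika, **23** (1976), 4–9.

[2] D. A. Goldston, J. Pintz and C. Y. Yıldırım. Primes in tuples I. Ann. of Math., **170** (2009), 819–862.

[3] B. Green. A Szemerédi-type regularity lemma in abelian groups, with applications. Geom. Funct. Anal., **15** (2005), 340–376.

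[4] B. Green and T. Tao. The primes contain arbitrarily long arithmetic progressions. Ann. of Math., **167** (2008), 481–547.

[5] L. Guth and J. Maynard. New large value estimates for Dirichlet polynomials. arXiv:2405.20552.

[6] H. Iwaniec and E. Kowalski. Analytic Number Theory. Colloquium Publ., **53**, Amer. Math. Soc., Providence 2004.

[7] J. Kaczorowski, A. Perelli and J. Pintz. A note on the exceptional set for Goldbach's problem in short intervals. Monatsh. Math., **116** (1993), 275–282.

[8] K. Matomäki, M. Radziwiłł, X. Shao, T. Tao and J. Teräväinen. Higher uniformity of arithmetic functions in short intervals II. Almost all intervals. arXiv:2411.05770.

[9] K. Matomäki, M. Radziwiłł and T. Tao. Correlations of the von Mangoldt and higher divisor functions I. Long shift ranges. Proc. London Math. Soc., **118** (2019), 284–350.

[10] J. Maynard. Small gaps between primes. Ann. of Math., **181** (2015), 383–413.

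[11] Y. Motohashi and J. Pintz. A smoothed GPY sieve. Bull. London Math. Soc., **40** (2008), 298–310.

[12] A. Selberg. On the normal density of primes in small intervals, and the difference between consecutive primes. Arch. Math. Naturvid., **47** (1943), 87–105.

[13] X. Shao. Narrow arithmetic progressions in the primes. Int. Math. Res. Not. (2017), 391–428.

[14] J. Stadlmann. Bounded gaps between primes. arXiv:2608.31126.

[15] T. Tao and T. Ziegler. Narrow progressions in the primes. Analytic Number Theory: In Honor of Helmut Maier's 60th Birthday, Springer, Cham 2015, pp. 357–379.

[16] Y. Zhang. Bounded gaps between primes. Ann. of Math., **179** (2014), 1121–1174.
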